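\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}

\def\cA{{\mathcal A}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cV{{\mathcal V}}
\def\sA{{\mathsf A}}
\def\sD{{\mathsf D}}
\def\bA{{\mathbb A}}
\def\bP{{\mathbb P}}
\def\bZ{{\mathbb Z}}
\def\bR{{\mathbb R}}
\def\bC{{\mathbb C}}
\def\rH{{\mathrm H}}
\def\Pic{\mathrm{Pic}}
\def\Gal{\mathrm{Gal}}
\def\Nrd{\mathrm{Nrd}}

\begin{document}

\title[Stably rational real cubics]{Stable rationality of singular cubic threefolds over $\bR$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which real singular cubic threefolds are stably rational, apart from cones and four configurations of singularities. Those with connected real locus form exactly three stable birational classes.
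\end{abstract}

\maketitle

\section{Introduction}

This note concerns the stable birational geometry of singular cubic threefolds over the real numbers. It builds on the case-by-case analysis of Cheltsov, Tschinkel, and Zhang \cite{CTZ}.

Let $X\subset\bP^4$ be a geometrically irreducible singular real cubic which is not a cone. A real singular point makes $X$ rational, so we always assume that there is none. Let $\tilde X$ be a resolution of singularities, and put $\Gamma=\Gal(\bC/\bR)$. There are two classical necessary conditions for the stable rationality of $X$:
\begin{itemize}
\item {\em topology}: $X(\bR)$ is connected;
\item {\em cohomology}: $\rH^1(\Gamma,\Pic(\tilde X_\bC))=0$, which we call condition {\bf (H1)}.
\end{itemize}
The paper \cite{CTZ} lists the configurations of singularities, determines when {\bf (H1)} fails, and gives criteria for connectedness. In nine families, it leaves open whether connectedness implies stable rationality. We prove that it does in all nine, and we classify the cubics failing {\bf (H1)} up to stable birationality.

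Call $X$ {\em exceptional} if $X_\bC$ is of one of the types
$$
2\sA_1,\qquad 2\sA_2,\qquad 2\sA_3\text{ with a plane},\qquad 4\sA_1\text{ with a plane}.
$$

\begin{theo}\label{thm:main}
Among nonexceptional cubics $X$:
\begin{enumerate}
\item $X$ is stably rational over $\bR$ if and only if $X(\bR)$ is connected and {\bf (H1)} holds;
\item those failing {\bf (H1)} form exactly three stable birational classes, two with connected and one with disconnected real locus.
\end{enumerate}
\end{theo}

Thus nonexceptional cubics with connected real locus have exactly three stable birational types. Without connectedness there are uncountably many, by Proposition~\ref{prop:isogeny}. In detail:
\begin{itemize}
\item Two singular points:
\begin{itemize}
\item $2\sA_3$ with no plane, $2\sA_4$, $2\sD_4$: stably rational if and only if $X(\bR)$ is connected.
\item $2\sA_5$: in one of the classes in (2).
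\end{itemize}
\item Four singular points:
\begin{itemize}
\item $4\sA_1$ with no plane, $2\sA_2+2\sA_1$, $4\sA_2$, $2\sA_3+2\sA_1$ with three planes: stably rational if and only if $X(\bR)$ is connected.
\item $2\sD_4+2\sA_1$: rational or in one of the classes in (2); all three occur.
\end{itemize}
\item Six or eight singular points:
\begin{itemize}
\item $6\sA_1$ with three planes: stably rational if and only if $X(\bR)$ is connected.
\item $6\sA_1$ with no plane, $8\sA_1$: rational or in one of the classes in (2).
\end{itemize}
\item A conic of singular points: stably rational if and only if $X(\bR)$ is connected.
\end{itemize}
All other nonexceptional cubics are rational, by \cite{CTZ}. That paper also decides the rationality of exceptional cubics. Their stable rationality is not decided here, and we do not claim that our stably rational cubics are rational.

The closest earlier work is that of Colliot-Th\'el\`ene and Pirutka \cite{CTP} on the threefolds $x^2+y^2+z^2=u\,p(u)$, with $p$ positive. For quadratic $p$, these are cubics singular along a conic. They showed that universal $\mathrm{CH}_0$-triviality is equivalent to the vanishing of an explicit symbol, proved the vanishing in many cases, and asked about stable rationality. Benoist and Pirutka \cite{BP} found such a cubic which is not stably rational over the field of real Puiseux series. Hence Theorem~\ref{thm:main} does not extend to all real closed fields. Stably rational smooth cubic threefolds were constructed by Tschinkel and Zhang \cite{TZ}, using universal torsors as in \cite{BCSS}.

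In Section~\ref{sect:forms} we introduce two families of birational models. In Section~\ref{sect:coho} we adapt the symbol of \cite{CTP} to a ramified quaternion algebra on an elliptic curve, and prove that it vanishes; this uses Weierstrass approximation. In Section~\ref{sect:norm} we deduce stable rationality, by fibering the solutions of a norm equation in two ways. One fibration uses Hecke modifications, familiar from moduli of vector bundles \cite{KS}. The other uses deformations of sections, as in \cite[Chapter II]{Kol}. Section~\ref{sect:tors} treats the cubics failing {\bf (H1)} by the torsor method of \cite{CSS}.

\section{Normal forms}
\label{sect:forms}

Birational maps are defined over $\bR$. We write $N(y)=y_1^2+y_2^2$ for $y=y_1+iy_2$. We use two theorems of Witt \cite{W1}, \cite{W2}:
\begin{itemize}
\item[(W1)] A Brauer class of the function field of a real curve is trivial if it is trivial at all but finitely many real points.
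\item[(W2)] A quadratic form of rank $\ge3$ over $\bR(u)$ is isotropic if it is indefinite for all but finitely many $u\in\bR$.
\end{itemize}
Applying (W2) repeatedly to $q\perp-q'$ shows that forms $q,q'$ over $\bR(u)$ with the same rank, determinant, and signatures are isometric.

The first family consists of the quadric surface bundles
\begin{equation}\label{eqn:Y}
Y(f,g):\quad x^2+y^2=g(u)\,(z^2+f(u)).
\end{equation}
Here $f\in\bR[u]$ is a monic separable cubic, and either $g=-1$, or $g=c-u$ with $f(c)>0$. A general real fiber has no real points exactly when $f(u)>0>g(u)$. We say that $Y(f,g)$ is of {\em connected type} if these $u$ form an interval, that is, if
\begin{itemize}
\item $g=-1$ and $f$ has one real root, or
\item $g=c-u$ and $c$ exceeds all real roots of $f$.
\end{itemize}
Otherwise, smooth projective models of $Y(f,g)$ have disconnected real locus.

The second family consists of the intersections of two quadrics
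\begin{equation}\label{eqn:T}
T=\{N(y)=L_1L_2,\quad N(z)=M_1M_2\}\subset\bP^5
\end{equation}
with smooth real points, where $L_1,L_2,M_1,M_2$ are pairwise nonproportional real linear forms in $t_0,t_1$.

\begin{lemm}\label{lemm:bundle}
Let $Z\to\bP^1$ be a real quadric surface bundle with smooth real points, whose determinant is a separable binary quartic $\Delta$, modulo squares. Let $J\subset\bP^1(\bR)$ be the union of arcs over which the fibers have no real points, ignoring finite sets. If at most one endpoint of $J$ is not a root of $\Delta$, then $Z$ is rational or birational to some $Y(f,g)$.
\end{lemm}

\begin{proof}
If $J$ is empty, then (W2) gives a section, and $Z$ is rational. Assume that $J\neq\emptyset$. The pair $(\Delta,J)$ determines the signatures of the fibers up to sign, and the signs can be adjusted by scaling the form by a polynomial. So $(\Delta,J)$ determines the generic fiber.

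The set $J$ lies in $\{\Delta>0\}$ and has at least two endpoints. Hence $\Delta$ has real roots, and $\{\Delta>0\}$ consists of one or two arcs. We move a suitable root to $\infty$, so that $\Delta$ becomes a monic cubic $f$. There are three possibilities.
\begin{itemize}
\item $J=\{\Delta>0\}$. Then $Z$ is birational to $Y(f,-1)$.
\item $J$ is one of two arcs of $\{\Delta>0\}$. We may assume that $J=(e_3,\infty)$, where $e_1<e_2<e_3$ are the roots of $f$. Then $Z$ is birational to $1+\sum_j(u-e_j)x_j^2=0$, which is linear in $u$, hence rational.
\item $J$ has an endpoint $c$ with $\Delta(c)>0$. It consists of an arc from $c$ to an adjacent root and, possibly, the other arc of $\{\Delta>0\}$. We may assume that $J=\{u>c,\ f(u)>0\}$, and $Z$ is birational to $Y(f,c-u)$.\qedhere
\end{itemize}
\end{proof}

\begin{lemm}\label{lemm:rank4}
Let $V\subset\bP^5$ be a geometrically integral threefold cut out by two real quadrics of rank $\le4$. Assume that $V$ is not a cone and has smooth real points. Then $V$ is rational or of the form \eqref{eqn:T}.
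\end{lemm}

\begin{proof}
Projection from a real singular point maps $V$ birationally to a quadric, which is rational. So assume that there is no such point. Then each of the two forms is definite on the kernel of the other. Completing squares, we obtain equations $N(y)=l$ and $N(z)=m$, with binary quadratic forms $l,m$ in $t_0,t_1$.

If $l$ is semidefinite, then it is the norm of a linear form, and $V$ is birational to the product of a circle and the quadric $N(z)=m$. Thus $V$ is rational. The same applies to $m$. Otherwise, $l$ and $m$ have two real roots each. A common root would give a real singular point.
\end{proof}

\subsection*{Cubics with a plane}

\begin{prop}\label{prop:plane}
Let $\Pi\subset X$ be a real plane, and let $m$ be the number of real hyperplanes through $\Pi$ whose residual quadric has rank $\le2$.
\begin{enumerate}
\item If $m=1$, then $X$ is rational or birational to some $Y(f,g)$.
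\item If $m\ge2$, then $X$ is rational or birational to some $T$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $X=\{x_4Q_1+x_5Q_2=0\}$. The residual quadrics are given by
$$
q_t=(t_0Q_1+t_1Q_2)(x_1,x_2,x_3,t_0w,t_1w),
$$
and $D=\det(q_t)$ is a binary sextic. The total space of this bundle is isomorphic to $X$ over the smooth locus of $X$, so it has no real singular points. Therefore, for real $t$, the derivative of $q_t$ is definite on the kernel of $q_t$. If this kernel has dimension $r$, then $D$ vanishes to order exactly $r$, and the signature jumps by $2r$. Since $X$ is irreducible, $r\le3$.

Let $m=1$. Then $D=\ell^2\Delta$, with $\ell$ linear, and all real roots of $\Delta$ are simple. If no $q_t$ is definite, then $X$ is rational by (W2). Otherwise, the signature passes from $4$ to $-4$ along a half-turn from $t$ to $-t$, so $D$ has at least four real roots, counted with multiplicity. Then $\Delta$ has at least two real roots and is thus separable. Lemma~\ref{lemm:bundle} applies.

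Let $m\ge2$, and take $x_4=0$ and $x_5=0$ to be two of the hyperplanes. Then $X$ is the birational projection of
$$
V=\{Q_1+x_5w=Q_2-x_4w=0\}\subset\bP^5
$$
from a smooth point. Both quadrics have rank $\le4$, and $V$ is not a cone because $X$ is not. Lemma~\ref{lemm:rank4} applies.
\end{proof}

\subsection*{Cubics with no plane}

The following conic bundle appears in \cite[Section 3]{CTZ}. We need the singularities of its discriminant.

\begin{lemm}\label{lemm:quartic}
Assume that $X_\bC$ contains no plane and has isolated singularities, including a conjugate pair of type $\sA_k$. Then $X$ is birational to $N(y)=F(x_3,x_4,x_5)$, for a real quartic $F$. The curve $F=0$ has one singular point for each further singular point of $X_\bC$, of the same type, and two points of type $\sA_{k-2}$ if $k\ge3$. It has no other singular points, and none is real.
\end{lemm}

\begin{proof}
Place the pair at $[1:\pm i:0:0:0]$, and put $\eta=x_1+ix_2$. Then $X$ is given by
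$$
\ell\,\eta\bar\eta+q\,\eta+\bar q\,\bar\eta+h=0,
$$
where $\ell\ne0$, $q$, $h$ are forms in $x_3,x_4,x_5$ of degrees $1,2,3$, and $\ell,h$ are real. The substitution $y=\ell\eta+\bar q$ gives
$$
N(y)=F:=q\bar q-\ell h.
$$
This is an isomorphism over $\ell\neq0$, so the singularities match there.

Since $X_\bC$ contains no plane, the forms $\ell,q,\bar q,h$ have no common zero. Hence $X_\bC$ has no further singular point over $\ell=0$, and $F=0$ is smooth where $\ell=q=\bar q=0$. At the remaining points of $F=\ell=0$, exactly one of $q,\bar q$ vanishes. These points are not real, and by symmetry it suffices to treat those with $q\ne0$.

In the chart $\bar\eta=1$, the cubic reads $\eta(\ell+q)+\bar q+h=0$. So the curve $G=\{\bar q+h=0\}$ on the smooth surface germ $S=\{\ell+q=0\}\subset\bA^3$ has an $\sA_k$-point at the origin. Projection from the origin identifies the blowup of $S$ with $\bP^2$ near the points with $\ell=0$, $q\ne0$. As $F=q(\bar q+h)$ on $S$, it identifies the strict transform of $G$ with $F=0$.

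This strict transform is smooth for $k\le2$, and has a single $\sA_{k-2}$-point for $k\ge3$. The quadratic and cubic terms of $G$ both vanish in the direction of this point. So $q=0$ there would force $\bar q=h=0$, which is excluded.
\end{proof}

\begin{prop}\label{prop:noplane}
Let $X$ and $F$ be as in Lemma~\ref{lemm:quartic}.
\begin{enumerate}
\item If $F=0$ has singularities $2\sA_1$ or $2\sA_2$, then $X$ is rational or birational to some $Y(f,g)$.
\item If $F=0$ has singularities $4\sA_1$ or $2\sA_3$, then $X$ is rational or birational to some $T$.
\end{enumerate}
\end{prop}

\begin{proof}
The curve $F=0$ contains no line, as it has no real singular point. Choose coordinates in which it is singular at $x_3=x_4^2+x_5^2=0$. Then
$$
F=Q_2(x_4^2+x_5^2,\ x_3x_4,\ x_3x_5,\ x_3^2)
$$
for a quadratic form $Q_2$. The four arguments map $\bP^2$ birationally to a quadric $Q_1=0$ of signature $(3,1)$. So $X$ is birational to
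$$
V=\{Q_1=0,\ N(y)=Q_2\}\subset\bP^5,
$$
which is not a cone.

(1) The map to $Q_1=0$ blows up the two singular points and contracts the line through them, which meets $F=0$ nowhere else. Hence the curve $Q_1=Q_2=0$ is smooth, and $\det(uQ_1-Q_2)$ is a separable quartic.

Fix a smooth point $v_0\in V(\bR)$. A general $v\in V$ is orthogonal to $v_0$ for exactly one of the forms $N(y)-Q_2+uQ_1$, and gives an isotropic line in $v_0^\perp/v_0$. Conversely, a general such line determines $v$. So $V$ is birational to the quadric surface bundle obtained by splitting off a hyperbolic plane from this form. Its signature changes only at the roots of the quartic and at $\infty$. Lemma~\ref{lemm:bundle} applies.

(2) By the genus formula, $F=0$ is a union of two conics. If they are conjugate, then $F$ is a norm, up to a sign. The sign is positive since $X$ has smooth real points, and $X$ is rational. If both conics are real, we may take $Q_2$ to be a product of two real linear forms, and Lemma~\ref{lemm:rank4} applies.
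\end{proof}

\section{Cohomology}
\label{sect:coho}

In this section and the next, $Y=Y(f,g)$ is of connected type. Let $E$ be the elliptic curve $v^2=f(u)$, with origin $\infty$. Let $A$ be the quaternion algebra $(-1,g)$ over $\bR(E)$, and $\alpha$ its class.

We write $s$ for the $u$-coordinate on $Y$, to distinguish it from the one on $E$. Put
$$
\begin{array}{lll}
d=4, & a_s=u-s, & \text{if } g=-1,\\[2pt]
d=2, & a_s=(u-s)/(c-s),\quad & \text{if } g=c-u.
\end{array}
$$
Let $\mu_1,\dots,\mu_d$ be coordinates on $\bA^d$, and set
\begin{equation}\label{eqn:a}
k=\bR(Y\times\bA^d),\qquad a=(\mu_1^2+\dots+\mu_d^2)\,a_s\in k(E).
\end{equation}

\begin{lemm}\label{lemm:phi}
There is a finite real morphism $\phi:E\to\bP^1$ such that every point of $E(\bR)$ with $g<0$ is the only real point in its fiber.
\end{lemm}

\begin{proof}
Let $K$ be the closure of $\{g<0\}$ in $E(\bR)$, and let $O$ be the component of $E(\bR)$ containing $\infty$. Either $K$ is a proper closed arc in $O$, or $K=O=E(\bR)$. Choose a $C^\infty$ map $\psi:E(\bR)\to\bP^1(\bR)$ which is a diffeomorphism on $O$. On the other component, if there is one, let $\psi$ be constant with value outside $\psi(K)$.

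The real line bundles $\psi^*\cO(1)$ and $\cO_E(\infty)|_{E(\bR)}$ are isomorphic, since both are nontrivial exactly on $O$. So $\psi$ is the ratio of two $C^\infty$ sections of the latter, without common zeros. By the Weierstrass theorem, these can be approximated in the $C^1$ topology by rational sections regular on $E(\bR)$. For a close enough approximation, the ratio $\phi$ is still a diffeomorphism on $O$, and maps the other component outside $\phi(K)$.
\end{proof}

\begin{prop}\label{prop:norm}
The function $a$ is a reduced norm from $A\otimes_{\bR(E)}k(E)$.
\end{prop}

\begin{proof}
By \cite[Theorem 12.2]{MS}, this is equivalent to the vanishing of
$$
\xi=\alpha\cup(a)\in\rH^3(k(E),\bZ/2).
$$

We first check that $\xi$ is unramified on $E_k$. At $\infty$, both $g$ and $a$ have even order. At a zero of $g$, the residue is $(-1,\mu_1^2+\mu_2^2)=0$. At $u=s$, the residue is $(-1,g(s))$ over $k(\sqrt{f(s)})$. Over this field, \eqref{eqn:Y} expresses $g(s)$ as a quotient of sums of two squares, so this residue vanishes as well.

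Let $\phi$ be as in Lemma~\ref{lemm:phi}. Let $C$ be the normalization of the union of the components of $E\times_{\bP^1}E$ other than the diagonal, with projections $p_1,p_2$. We have $g\circ p_1>0$ at all but finitely many real points of $C$. By (W1), $p_1^*\alpha=0$. Therefore
$$
\phi^*\phi_*\xi=\xi+p_{2*}p_1^*\xi=\xi.
$$
The corestriction $\phi_*\xi$ is unramified on $\bP^1_k$, so it comes from $\rH^3(k,\bZ/2)$. Thus $\xi$ is constant, and we may evaluate it at any $k$-point. If $g=-1$, its value at $\infty$ is $(-1,-1,\mu_1^2+\dots+\mu_4^2)=0$. If $g=c-u$, its value at a real point with $g>0$ is zero.
\end{proof}

\section{Norm equations}
\label{sect:norm}

\begin{prop}\label{prop:stable}
Every $Y(f,g)$ of connected type is stably rational over $\bR$.
\end{prop}

For a sheaf on $E$, the twist by $\cO(n\infty)$ is denoted by $(n)$. Let $\epsilon\in\{0,1\}$ be the degree of $g$. Consider the order
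$$
\cA=\cO\oplus\cO\,\mathbf i\oplus\cO(-\epsilon)\,\mathbf j\oplus\cO(-\epsilon)\,\mathbf{ij}\subset A,\qquad \mathbf i^2=-1,\quad \mathbf j^2=g.
$$
It is an Azumaya algebra away from the zeros of $g$, with reduced norm $\Nrd=x_0^2+x_1^2-g(x_2^2+x_3^2)$.

Let $B=\rH^0(\cO(2))$ be the affine plane of polynomials of degree $\le1$ in $u$. Its general element has the form $\lambda a_s$. The function \eqref{eqn:a} defines a dominant rational map $Y\times\bA^d\dashrightarrow B$. Its generic fiber is birational to the product of the quadrics
\begin{equation}\label{eqn:fiber}
x^2+y^2=g(s)(z^2+f(s))\qquad\text{and}\qquad\mu_1^2+\dots+\mu_d^2=\lambda.
\end{equation}

For $n\ge1$, let $W$ be the real variety of solutions of
\begin{equation}\label{eqn:W}
\Nrd(q)=b\cdot\Nrd(q'),\qquad b\in B,\quad q\in\rH^0(\cA(n+1)),\quad q'\in\rH^0(\cA(n)),
\end{equation}
satisfying two open conditions:
\begin{itemize}
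\item[(a)] the section $g\,b\,\Nrd(q')$ of $\cO(2\epsilon+2+2n)$ has only simple zeros, and does not vanish at $\infty$;
\item[(b)] if $P,P'$ are the zeros of $b$, then $q(P)$ and $q(P')$ have different right annihilators.
\end{itemize}
Condition (b) makes sense because $P$ and $P'$ have the same $u$-coordinate $s$, so that both fibers of $\cA$ equal $(-1,g(s))$.

\begin{lemm}\label{lemm:W1}
If $W$ is nonempty, then it is irreducible and rational over $\bR$.
\end{lemm}

\begin{proof}
Let $\cP$ be the variety of pairs $(q',I)$, where the zero scheme $Z$ of $\Nrd(q')$ is reduced and avoids $\infty$ and the zeros of $g$, and $I\subset\cA|_Z$ is a right ideal of rank two. Such ideals are parametrized by a conic over $Z$, which has the point $q'\cA|_Z$. The fiber of $\cP$ over the generic $q'$ is thus a Weil restriction of $\bP^1$, and $\cP$ is rational.

For a point of $W$, the zeros of $\Nrd(q)$ are simple, so $q$ is a nonzero zero divisor at each of them. Setting $I=q\cA|_Z$ gives a morphism $W\to\cP$. Conversely, given $(q',I)$, let $\cK\subset\cA(n+1)$ be the sheaf of sections whose restriction to $Z$ lies in $I$. Every $q\in\rH^0(\cK)$ solves \eqref{eqn:W} for a unique $b$. It suffices to prove that $\rH^1(\cK)=0$ on the image of $W$, for then $W$ is open in a vector bundle over an open subset of $\cP$.

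We may check this over $\bC$. Away from $P$ and $P'$, we have $\cK=q\cA$. Left multiplication by $q^{-1}$ identifies $\cK$ with the sheaf of rational sections of $\cA$ which are regular elsewhere and have at most simple poles at $P$ and $P'$, with polar parts in the right annihilators $R$ of $q(P)$ and $R'$ of $q(P')$. Hence
$$
\rH^1(\cK)=\mathrm{coker}\big(R\oplus R'\to\rH^1(\cA)\big).
$$
Each of the four summands of $\cA$ has one-dimensional $\rH^1$, dual to the span of $du/v$. So $\rH^1(\cA)$ is identified with $(-1,g(s))\simeq M_2(\bC)$, and the map is the sum of residues. Its image is $R+R'$. By (b), $R$ and $R'$ are distinct minimal right ideals, so they span $M_2(\bC)$.
\end{proof}

\begin{lemm}\label{lemm:W2}
For $n\gg0$, the fiber of $W\to B$ over $a\in B(k)$ contains a nonempty open subset which is rational over $k$.
\end{lemm}

\begin{proof}
On $E_k$, consider the quadratic form
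$$
\Psi:\cV=\cA(1)\oplus\cA\to\cO(2),\qquad\Psi(q,q')=\Nrd(q)-a\,\Nrd(q').
$$
By Proposition~\ref{prop:norm}, it is hyperbolic over $k(E)$. So $\cV$ has a totally isotropic subbundle $\Lambda$ of rank four. Put $\cF=\cV/\Lambda$. The polar form of $\Psi$ induces a generically perfect pairing $\cF\times\Lambda\to\cO(2)$.

This pairing is nonzero at every geometric point. Indeed, $\Psi$ degenerates only at the zeros of $ag$. There it is locally $\Psi_0\perp\pi\Psi_1$, with $\pi$ a uniformizer and $\Psi_0,\Psi_1$ unimodular of rank four. If the pairing vanished at such a point, the fiber of $\Lambda$ would be the radical of $\Psi$. Dividing $\Psi|_\Lambda=0$ by $\pi$ would then give $\Psi_1\equiv0\pmod\pi$, which is false.

\smallskip
{\em Step 1.} We claim that for $n\gg0$ and general $x\in\rH^0(\cF(n))$, the map $x:\Lambda(n)\to\cO(2n+2)$ is surjective, and its kernel $\cK_x$ satisfies
\begin{equation}\label{eqn:vanish}
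\rH^1(\cK_x(-Z))=0\quad\text{for all effective divisors $Z$ of degree $\le2$}.
\end{equation}
We work over $\bar k$. Since $\cF(n)$ is globally generated, the vanishing of the map $x$ at a given point has codimension four, except at finitely many points, where the codimension is still positive. This gives surjectivity, and $\deg\cK_x=\deg\Lambda+2n-2$.

If \eqref{eqn:vanish} fails, then Serre duality gives a nonzero map $\cK_x\to\cO(Z)$. Its kernel is $\cN(n)$, for a subbundle $\cN\subset\Lambda$ of rank two with $\deg\cN\ge\deg\Lambda-4$. Such subbundles form a bounded family, independent of $n$. Moreover, $x$ is a section of $\cN^\perp(n)$, where $\cN^\perp\subset\cF$ has rank two.

Fix an embedding $\cF\subset\cO(m)^4$. Some coordinate projection embeds $\cN^\perp$ into $\cO(m)^2$, so $h^0(\cN^\perp(n))\le2(n+m)$. The $x$ violating \eqref{eqn:vanish} therefore form a set of dimension at most $2n+O(1)$. Since $h^0(\cF(n))=4n+O(1)$, the claim follows.

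\smallskip
{\em Step 2.} Let $U\subset\rH^0(\cF(n))$ be a dense open set of such $x$, defined over $k$. Let $W_1$ be the scheme of $w\in\rH^0(\cV(n))$ with $\Psi(w)=0$ whose image $x$ lies in $U$. We have $\rH^1(\Lambda(n))=0$, and
$$
\Psi(w+l)=\Psi(w)+x(l)\qquad\text{for }l\in\rH^0(\Lambda(n)).
$$
By \eqref{eqn:vanish}, the map $x$ is surjective on global sections. So $W_1\to U$ is a torsor under the vector bundle with fibers $\rH^0(\cK_x)$. Hence $W_1$ is rational over $k$.

\smallskip
{\em Step 3.} It remains to show that a general $w\in W_1(\bar k)$ satisfies (a) and (b). Let $\cQ\to E$ be the relative smooth locus of the cone $\Psi=0$ in the total space of $\cV(n)$. Its fibers are irreducible, because $\Psi$ has rank at least four everywhere.

Each $w\in W_1$ is a section of $\cQ$. Its normal bundle $\ker(d\Psi_w)$ is an extension of $\cF(n)$ by $\cK_x$. By \eqref{eqn:vanish}, restriction from $W_1$ to the sections of $\cQ$ over $Z$ is a smooth morphism whenever $\deg Z\le2$.

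In particular, a general $w$ takes general values at any two given points. The fibers of $\cQ$ over $P$ and $P'$ are given by $\Nrd(q)=0$, $q\ne0$, so (b) holds. Since $\Nrd(q')$ vanishes identically on no fiber of $\cQ$, we also get $\Nrd(q')\ne0$ at $\infty$ and at the zeros of $ag$.

Over any other point $p$, the equation $\Nrd(q')=0$ cuts out the reduced divisor $\Nrd(q)=\Nrd(q')=0$ in the fiber. Taking $Z=2p$, we see that a double zero of $\Nrd(q')$ at $p$ is a condition of codimension at least two on $W_1$. As $p$ varies in a curve, a general $w$ satisfies (a).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
Take $n\gg0$. By Lemmas~\ref{lemm:W1} and~\ref{lemm:W2}, $W$ is rational and dominates $B$. Form the product, over $\bR(B)$, of the generic fibers of $W$ and $Y\times\bA^d$. It is integral, because the quadrics \eqref{eqn:fiber} are geometrically integral. By Lemma~\ref{lemm:W2}, its function field is purely transcendental over $k$.

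This field is also purely transcendental over $\bR(W)$, since both quadrics \eqref{eqn:fiber} have points over $\bR(W)$. Indeed, the first is given by the form $\langle1,1,-g(s),-g(s)f(s)\rangle$. After adjoining $\sqrt{f(s)}$, this becomes the norm form of $(-1,g(s))$, which has the isotropic vector $q(P)$. A form of rank four which is isotropic over its discriminant extension is isotropic \cite[Chapter VII, Section 3]{Lam}.

For the second, compare leading coefficients in \eqref{eqn:W} if $g=-1$, and evaluate at $(c,\sqrt{f(c)})$ if $g=c-u$. We find that $\lambda$ is a quotient of nonzero sums of $d$ squares, hence a sum of $d$ squares.

Thus $Y$ is stably birational to the rational variety $W$.
\end{proof}

\section{Intersections of two quadrics}
\label{sect:tors}

Let $T$ be as in \eqref{eqn:T}. The arcs $I_L=\{L_1L_2>0\}$ and $I_M=\{M_1M_2>0\}$ in $\bP^1(\bR)$ meet, because $T$ has smooth real points. They are in one of three positions:
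\begin{itemize}
\item {\em nested}: one contains the other, say $I_L\subset I_M$;
\item {\em interlaced}: their endpoints alternate;
\item {\em split}: their intersection has two components.
\end{itemize}

\begin{prop}\label{prop:T}
Two threefolds $T,T'$ of the form \eqref{eqn:T} are stably birational if and only if their arcs are in the same position.
\end{prop}

\begin{proof}
Assume that the positions agree. After relabeling, there is a diffeomorphism of $\bP^1(\bR)$ carrying the arcs of $T$ to those of $T'$, and the zeros of $L_j,M_j$ to those of $L_j',M_j'$. Lift it to an odd map from the unit circle to $\bR^2\setminus\{0\}$. Approximate the lift in the $C^1$ topology by a pair $\phi$ of binary forms of the same odd degree, keeping its values over the four zeros.

Then $\phi$ induces a diffeomorphism with the same properties, so
$$
L_j'(\phi)=L_jh_j,\qquad M_j'(\phi)=M_jh_{j+2},\qquad j=1,2,
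$$
where the forms $h_j$ have no real zeros, and $h_1h_2,h_3h_4>0$. Changing the signs of both $L_j'$ or of both $M_j'$, we may assume that all $h_j$ are positive. Write $h_j=N(r_j)$, with complex binary forms $r_j$. We obtain a rational map
\begin{equation}\label{eqn:map}
T\dashrightarrow T',\qquad(t,y,z)\mapsto(\phi(t),\,r_1r_2y,\,r_3r_4z).
\end{equation}
It pulls back $\xi'=L_1'/M_1'$ to a norm times $\xi=L_1/M_1$.

Consider
$$
Z=\{N(\nu)=\xi\xi'\}\subset T\times T'\times\bA^2,
$$
and let $Z_K$ be its generic fiber over $K=\bR(T)$. Then $Z_K\times\bA^2$ is birational to the affine $K$-variety
\begin{equation}\label{eqn:torsor}
N(w_1)=L_1',\quad N(w_2)=L_2',\quad N(w_3)=\xi M_1',\quad N(w_4)=\xi M_2'.
\end{equation}
Indeed, given $w_1\in\bA^2$, scale the homogeneous coordinates of $T'$ so that $L_1'=N(w_1)$, and set $w_2=y'/w_1$, $w_3=\nu M_1'/w_1$, $w_4=\xi z'/w_3$.

Eliminating $t'$ from \eqref{eqn:torsor} leaves two diagonal hermitian equations on $K(i)^4$. By \eqref{eqn:map}, they have a solution with all $w_j\ne0$, which is a smooth point. Take it as the first basis vector. The equations become affine linear in the two $K$-coordinates of the first variable. Their determinant is not identically zero, since the point is smooth. So \eqref{eqn:torsor} is rational over $K$, and $Z$ is stably birational to $T$. By symmetry, it is also stably birational to $T'$.

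For the converse, we use the fiber product $\hat T$ of the conic bundles $N(y)=L_1L_2$ and $N(z)=M_1M_2$ over $\bP^1$. It is a smooth projective model of $T$, since their singular fibers lie over different points. Its real locus is fibered in tori over $I_L\cap I_M$, with one of the two circles collapsing at each endpoint. So $\hat T(\bR)$ is disconnected in the split case, $S^3$ in the interlaced case, and $S^2\times S^1$ in the nested case.

To separate the last two cases, let $V$ be a smooth projective real variety. The first Chern classes of $D\in\Pic(V_\bC)$ and of its conjugate $\bar D$ have opposite restrictions to $V(\bR)$. Restricting classes with $\bar D=-D$ therefore defines a homomorphism
$$
\rho:\rH^1(\Gamma,\Pic(V_\bC))\to\rH^2(V(\bR),\bZ/2).
$$
Birational morphisms and products with projective spaces induce isomorphisms on the source and injections on the target. So the vanishing of $\rho$ is a stable birational invariant.

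In the interlaced case, the target of $\rho$ is zero. In the nested case, take
$$
D=\{L_1=y=0\}-\{M_1=z=0\}.
$$
Then $D+\bar D$ is a difference of two fibers, hence trivial. The second divisor misses $\hat T(\bR)$, and the first meets $S^2\times\{\mathrm{pt}\}$ transversally in one point. Hence $\rho(D)\ne0$.
\end{proof}

\begin{exam}\label{exam:three}
For $b\ne\pm2$, the cubic
$$
x_3(x_1^2+x_2^2)+x_5(x_3^2+x_4^2+bx_3x_5+x_5^2)=0
$$
has $2\sD_4+2\sA_1$-singularities, none of them real, and fails {\bf (H1)} by \cite[Section 2]{CTZ}. Put $w=(x_4^2+x_5^2)/x_3$ and
$$
t_0=x_5,\quad t_1=x_3+w,\quad y=x_1+ix_2,\quad z=x_3-w+2ix_4.
$$
This maps the cubic birationally to
$$
N(y)=-t_0(t_1+bt_0),\qquad N(z)=t_1^2-4t_0^2.
$$
The arcs are nested for $b>2$, interlaced for $|b|<2$, and split for $b<-2$. By Proposition~\ref{prop:T}, the smooth projective models of every $T$ fail {\bf (H1)}.
\end{exam}

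\section{Isolated singularities}

We prove Theorem~\ref{thm:main} for cubics with isolated singularities. From \cite{CTZ} we use the following facts.
\begin{itemize}
\item A nonexceptional cubic whose type is not listed in the Introduction is rational.
\item Condition {\bf (H1)} can fail only for $2\sA_5$, $6\sA_1$ with no plane, $2\sD_4+2\sA_1$, and $8\sA_1$ \cite[Proposition 2.1]{CTZ}.
\item The planes are configured as stated below \cite[Sections 3--6]{CTZ}.
\end{itemize}

\subsection*{No plane}
The singular points on a plane in $X_\bC$ form the base scheme of a pencil of conics, of length four. An $\sA_{2j-1}$-point contributes $j$, and an $\sA_{2j}$-point cannot occur. So cubics of types $2\sA_4$, $2\sA_5$, $2\sA_2+2\sA_1$, and $4\sA_2$ contain no plane. For cubics with no plane, Lemma~\ref{lemm:quartic} and Proposition~\ref{prop:noplane} show that $X$ is rational or has the following model:
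$$
\begin{array}{|l|l|c|}
\hline
\text{singularities of }X_\bC&\text{singularities of }F=0&\text{model}\\\hline
2\sA_3,\ 2\sA_4,\ 4\sA_1,\ 2\sA_2+2\sA_1,\ 4\sA_2&2\sA_1\text{ or }2\sA_2&Y(f,g)\\
2\sA_5,\ 6\sA_1&2\sA_3\text{ or }4\sA_1&T\\\hline
\end{array}
$$

\subsection*{Three planes}
Here the types are $2\sD_4$, $2\sA_3+2\sA_1$, and $6\sA_1$. The three planes form a real hyperplane section, and at least one of them is real. Proposition~\ref{prop:plane} applies with $m=1$, so $X$ is rational or birational to some $Y(f,g)$.

\subsection*{Five planes}
For $2\sD_4+2\sA_1$ and $8\sA_1$, the planes form two real hyperplane sections, with one real plane in common. Proposition~\ref{prop:plane} applies with $m=2$, so $X$ is rational or birational to some $T$.

\smallskip
Suppose that $X(\bR)$ is connected and {\bf (H1)} holds. By Example~\ref{exam:three}, $X$ is not birational to any $T$. So it is rational or birational to some $Y(f,g)$, necessarily of connected type. By Proposition~\ref{prop:stable}, it is stably rational. This gives (1).

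If {\bf (H1)} fails, then $X$ is irrational and of one of the four types above, so it is birational to some $T$. Proposition~\ref{prop:T} and Example~\ref{exam:three} give (2).

\section{Non-isolated singularities}

By \cite[Section 7]{CTZ}, either $X$ is the chordal cubic, which is rational, or it is singular along a conic and given by
$$
x_4(x_1^2+x_2^2+x_3^2)+h=0,\qquad h\in(x_4,x_5)^2.
$$
In the second case, let $\Pi=\{x_4=x_5=0\}$. The residual quadric in $x_4=0$ contains $\Pi$, and all the others have the form $\langle1,1,1,\delta\rangle$. So $m=1$, and $J=\{\Delta>0\}$ in Lemma~\ref{lemm:bundle}. Thus $X$ is rational or birational to $Y(f,-1)$.

The latter has a smooth projective model $Y_f\to\bP^1$ whose singular fibers are four quadric cones. Its geometric Picard group is $\bZ^2$, with trivial action \cite[Sections 2 and 3]{CTP}. So {\bf (H1)} holds, and Proposition~\ref{prop:stable} shows that $X$ is stably rational when $X(\bR)$ is connected. This completes the proof of Theorem~\ref{thm:main}.

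We conclude by showing that disconnected real loci behave differently.

\begin{prop}\label{prop:isogeny}
Let $f,f'$ be monic cubics with three distinct real roots. If $Y_f$ and $Y_{f'}$ are stably birational, then the curves $E:v^2=f(u)$ and $E':v^2=f'(u)$ are related by a real isogeny of odd degree. In particular, the cubics $x^2+y^2+z^2+f(u)=0$ have uncountably many stable birational types.
\end{prop}

\begin{proof}
We use $\Gamma$-equivariant cohomology of complex points, with coefficients in $\bZ/2$. Let $\omega$ generate $\rH^1_\Gamma(\mathrm{pt})$, and let $e_1<e_2<e_3$ be the roots of $f$. The set
$$
\Sigma=\{(i\mathbf x,u):\ \mathbf x\in\bR^3,\ |\mathbf x|^2=f(u),\ e_1\le u\le e_2\}\subset Y_f(\bC)
$$
is an invariant $3$-sphere. Its two fixed points $p_1,p_2$ lie in the two components of $Y_f(\bR)$. The function $\mathbf x$ changes sign under conjugation and vanishes transversally at these points. Hence
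$$
\zeta:=[p_1]+[p_2]=\omega^3[\Sigma]\in\rH^6_\Gamma(Y_f(\bC)).
$$
The restriction of $\zeta$ to $\rH^*(Y_f(\bR))[\omega]$ is $\omega^3$ times a nonzero class in $\rH^3(Y_f(\bR))$. So $\zeta$ is not divisible by $\omega^4$.

Restricting a stable birational equivalence to general real slices gives rational maps $Y_f\dashrightarrow Y_{f'}$ and $Y_{f'}\dashrightarrow Y_f$, both bijective on real components. Their graphs act $\omega$-linearly on cohomology. Let $\Theta$ be the composite action. The class of a real point depends only on its component, so $\Theta\zeta=\zeta$. Therefore $\Theta[\Sigma]$ is not divisible by $\omega$, which means that its image in $\rH^3(Y_f(\bC),\bZ/2)$ is nonzero.

The integral cohomology of the rational threefold $Y_f(\bC)$ is torsion-free. The Abel--Jacobi map of the lines in the fibers identifies the intermediate Jacobian of $Y_f$ with $E$, over $\bR$ (cf.\ \cite[Introduction]{BP}). So the two graphs induce real homomorphisms $E\to E'\to E$ whose composite is nonzero modulo $2$. Every real endomorphism of $E$ is multiplication by an integer. This integer is odd, and so is the degree of $E\to E'$.
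\end{proof}

\end{document}
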